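# Bernoulli isomorphisms and the weak Pinsker property beyond amenable groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a criterion for a process over an arbitrary countably infinite group to be isomorphic to a Bernoulli shift. On every Cayley graph it applies to the plus state of the Ising model at all temperatures, the free and wired random-cluster measures, the free and wired uniform spanning forests, all determinantal processes with equivariant kernel, and all Gibbs measures in the Dobrushin regime. In the opposite direction, every non-amenable sofic group has a free mixing action of positive entropy with no nontrivial Bernoulli direct factor. This answers a question of Bowen and shows that the weak Pinsker property characterizes amenability among sofic groups.

## 1. Introduction

Throughout, $\Gamma$ is a countably infinite group, and actions preserve a standard probability measure.

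For amenable groups, two theorems describe the role of Bernoulli shifts. Ornstein theory [OW] recognizes them. Austin's weak Pinsker theorem [Au1] splits every free ergodic action as a Bernoulli shift times an action of arbitrarily small entropy. Bowen [Bo1] showed that the second theorem fails for free groups of large rank, and asked whether it fails for all non-amenable sofic groups [Bo1, §9, Question 8]. About the first, Austin, Bowen and Shriver write that beyond amenable groups "there is no known substitute for broader 'Ornstein theory'" [ABS]. We address both problems.

### Results

Write $[d]=\{1,\dots,d\}$ and $A=\{0,1\}^d$; any finite alphabet embeds in such an $A$. We identify $A^\Gamma$ with the subsets of $\Gamma\times[d]$.

**Theorem A.** *Let $\Gamma$ be any countably infinite group, and let $\mu$ be an invariant measure on $A^\Gamma$ in one of the following classes. Then $\Gamma\curvearrowright(A^\Gamma,\mu)$ is isomorphic to a Bernoulli shift with finite base.*

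* **(M) Monotone Gibbs states.** *Let $w$ be a positive invariant function on finite subsets of $\Gamma\times[d]$ with $w(M\cup M')w(M\cap M')\ge w(M)w(M')$, and with the ratios $w(M\cup\{b\})/w(M)$ bounded away from $0$ and $\infty$. The measure $\mu$ is the limit, as finite sets $W$ increase to $\Gamma$, of the probability measures proportional to $w$ on subsets of $W\times[d]$.*
* **(D) Determinantal measures.** *The measure $\mu$ is determinantal, and its kernel is a positive contraction on $\ell^2(\Gamma\times[d])$ commuting with $\Gamma$.*
* **(S) Summable influence.** *The action is faithful and $\sum_v c(v)<\infty$, where*
$$c(v)=\sup\big\|\mu(\sigma_e\in\cdot\mid\sigma_F=x,\ \sigma_v=a)-\mu(\sigma_e\in\cdot\mid\sigma_F=x)\big\|_{TV}.$$
*The supremum is over finite $F$ and conditions of positive probability.*

All three cases follow from one criterion, Theorem 6. On a Cayley graph with edges $(v,vs_i)$ indexed by $\Gamma\times[d]$, the following are therefore isomorphic to Bernoulli shifts.

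* The plus and minus states of the ferromagnetic Ising model, at every positive temperature and external field. For the plus state, use (M) with $M$ the set of minus spins.
* The free and wired random-cluster measures with $q\ge1$ and $0<p<1$. Use (M) with $M$ the set of open, respectively closed, edges.
* The free and wired uniform spanning forests, which are determinantal [BLPS].
* Finite-alphabet Gibbs measures of invariant, absolutely summable interactions satisfying Dobrushin's uniqueness condition. Dobrushin's comparison theorem gives (S).

If $\Gamma$ is sofic, it follows from [Bo2, Se1] that the sofic entropy of each of these systems is independent of the sofic approximation, equals its Rokhlin entropy, and classifies these systems up to isomorphism.

**Theorem B.** *Every non-amenable sofic group has a sofic approximation $\Sigma$ and a free mixing action of positive $\Sigma$-entropy with no nontrivial Bernoulli direct factor.*

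This action fails the weak Pinsker property for $\Sigma$-entropy, and hence for Rokhlin entropy. Combined with [Au1], this shows that **a countably infinite sofic group is amenable if and only if all its free ergodic actions have the weak Pinsker property.** Here one may use either Rokhlin entropy or all sofic entropies.

### Previous results

For amenable groups, Bernoullicity of Ising, random-cluster and determinantal measures follows from [OW, Ad, HJL, LT]. See [Au2] for recent work on equilibrium measures.

For general groups, these measures were known to be *factors* of Bernoulli shifts. See [HJL, HS] for monotone models, and OpenAI [O] for the free spanning forest and for determinantal processes on $\Gamma$. This does not give isomorphism, because over property (T) groups some factors of Bernoulli shifts are not Bernoulli [Po].

The known isomorphism theorems beyond amenable groups concern Bernoulli shifts themselves [Bo3, Se1] and special algebraic examples, due to Gaboriau–Seward and Lind–Schmidt (see the introduction of [Ha]). To my knowledge, Theorem A is new even for the high-temperature Ising model on a free group.

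Failure of the weak Pinsker property was known for free groups of large rank [Bo1]. Positive entropy without Bernoulli direct factors was known for the free product of $d$ copies of $\mathbb Z/k$, where $k>d\ge3$ [ABS]. That example also has completely positive entropy, which we do not claim for ours.

### Method and credits

We reveal the spins in an invariant order and ask whether the configuration can be recovered from the resulting iid innovations. This is a discrete analogue of the strong solutions used in [NSZ, O].

Section 3 turns recoverability into an isomorphism relative to an auxiliary free action. It combines a Baire argument in the style of Burton–Rothstein [BR], a random coding estimate, and the pseudorandom labels of Abért–Weiss [AW]. Working along amenable pieces of orbits follows [Bo3, Se1, Se2]. Section 4 removes the auxiliary action by finding it inside the process, using markers that can be located by reading few spins. Section 5 verifies the criterion for the three classes.

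Section 6 is independent of Sections 3–5. It proves Theorem B with expander codes [SS], following the use of parity checks in [ABS].

## 2. Preliminaries

The shift action is $(gx)_v=x_{g^{-1}v}$. Fix finite sets $e\in F_1\subset F_2\subset\cdots$ exhausting $\Gamma$. A function is *local* if it depends on finitely many coordinates. We write $B_h$ for a Bernoulli shift with a finite base of entropy $h$. We use Tucker-Drob's theorem that a faithful mixing action is free [TD].

An *environment* is a free ergodic action $\Gamma\curvearrowright(Z,m)$. A subset, partition, order or labelling of $\Gamma$ is *equivariant* if it depends measurably and equivariantly on $z\in Z$. The *density* of an invariant random subset of $\Gamma$ is the probability that it contains $e$. By ergodicity, two equivariant sets of equal density admit an equivariant bijection.

A *field* over $Z$ is an equivariant measurable map $z\mapsto\nu_z\in\operatorname{Prob}(A^\Gamma)$. It defines an action $Z\ltimes\nu$ on pairs $(z,\sigma)$, where $\sigma\sim\nu_z$.

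We use mass transport in the following form. If $D$ is the cell of $e$ in an invariant partition into finite sets, and $(k_v)$ is integrable and jointly invariant with the partition, then $\mathbb E\,|D|^{-1}\sum_{v\in D}k_v=\mathbb Ek_e$.

**Lemma 1** (after [AW]). *Let $Z$ be an environment and let $t\in\Omega^\Gamma$ be iid and independent of $z$. Let $\varphi_1,\dots,\varphi_k$ be bounded Borel functions of $(z,t)$ which depend on $t$ only through a finite set of coordinates $F(z)$, measurable in $z$. For every $\varepsilon>0$ there is a finite-valued Borel map $\theta:Z\to\Omega$ such that substituting $t_v=\theta(v^{-1}z)$ changes each $\mathbb E\varphi_i$ by less than $\varepsilon$.*

*Proof.* Let $z,z'$ be independent. The points $v^{-1}z$ for $v\in F(z)$ and $v^{-1}z'$ for $v\in F(z')$ are almost surely distinct. Choose a finite partition of $Z$ that separates them with probability at least $1-\delta$, and let $\theta$ give its cells iid labels. As a function of these labels, the new value of $\mathbb E\varphi_i$ has mean within $O(\delta)$ of the old value, and variance $O(\delta)$. Apply Chebyshev's inequality. ∎

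### Innovations

For $p\in\operatorname{Prob}(A)$ and $u\in[0,1]^d$, define $\kappa(p,u)\in A$ bit by bit: bit $i$ is $1$ exactly when $u_i$ is less than its conditional $p$-probability of being $1$, given the previous bits. The set $Q_a(p)=\{u:\kappa(p,u)=a\}$ is a box of volume $p(a)$.

The rules for $p$ and $p'$ first differ just after a prefix $y$ with probability at most $|p(y1)-p'(y1)|+|p(y)-p'(y)|$. Hence
$$\operatorname{Leb}\{u:\kappa(p,u)\ne\kappa(p',u)\}\le 2d\,\|p-p'\|_1.\tag{1}$$

Let $\sigma\sim\nu\in\operatorname{Prob}(A^\Gamma)$, and let $\prec$ be any total order on $\Gamma$. Let $p_v$ be the conditional law of $\sigma_v$ given $\sigma_{\prec v}$. Take iid uniform $V_v\in[0,1]^d$, independent of $\sigma$. The *innovation* $U_v$ is the image of $V_v$ under the coordinatewise increasing affine map onto $Q_{\sigma_v}(p_v)$.

Then $\sigma_v=\kappa(p_v,U_v)$, and $U_v$ is uniform and independent of $(\sigma,V)_{\prec v}$. Therefore $U$ is iid, and for each initial segment $I$ the family $U_{\Gamma\setminus I}$ is independent of $(\sigma,V)_I$. In particular,
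$$\text{the conditional law of $\sigma_I$ given $U$ depends only on $U_I$.}\tag{2}$$

Call $\nu$ *recoverable* for $\prec$ if $\sigma$ is almost surely a function of $U$. In that case $\sigma_I$ is a function of $U_I$, by (2).

Let $\mathcal F_P$ be the σ-algebra generated by $\sigma_P$. Call $\nu$ *hereditarily tail trivial* if
$$\bigcap_n\mathcal F_{P\cup F_n^c}=\mathcal F_P\pmod\nu\qquad\text{for every }P\subset\Gamma.$$
This holds if, for each $P$, the measure $\nu(\cdot\mid\sigma_P)$ is almost surely tail trivial.

**Lemma 2.** *If $\nu$ is hereditarily tail trivial, the law of $(\sigma,U)$ depends continuously on $\prec$, where orders carry the topology of pointwise convergence.*

*Proof.* If $P'\cap F_n=P\cap F_n$, then $\mathcal F_{P\cap F_n}\subset\mathcal F_{P'}\subset\mathcal F_{P\cup F_n^c}$. Both outer σ-algebras converge to $\mathcal F_P$. By martingale convergence, $P\mapsto\nu(\sigma_v=a\mid\sigma_P)$ is continuous into $L^2(\nu)$. Since $p_v(\sigma_v)>0$ almost surely, each $U_v$ is continuous in probability as a function of $\prec$. ∎

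## 3. A relative isomorphism theorem

A *schedule* over $Z$ consists of the following equivariant data:

* a partition of $\Gamma$ into *blocks* of one common finite size;
* a total order within each block;
* a *layer* function $\ell:\Gamma\to[k]$ that is constant on blocks.

Give the blocks iid uniform *times* in $[0,1]$, read from iid labels at their first sites. The *random order* of the schedule sorts sites by layer, then by time, then within blocks.

A field is **good** if $\nu_z$ is almost surely hereditarily tail trivial and, for each schedule, almost surely recoverable for its random order.

**Theorem 3.** *Let $\nu$ be a good field over an environment $Z$, and let $P$ be an equivariant set. There is $h\le\operatorname{density}(P)\log|A|$ such that the factor of $Z\ltimes\nu$ generated by $(z,\sigma|_P)$ is isomorphic over $Z$ to $Z\times B_h$, for every choice of $B_h$.*

*If $P=\Gamma$ and $L$ is any equivariant set, one may take*
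$$h\ge\mathbb E\big[1_{\{e\in L\}}\,H_{\nu_z}(\sigma_e\mid\sigma_{L\setminus\{e\}})\big].$$

### 3.1. Frames

A *frame* is an equivariant total order $\prec$ together with nested equivariant partitions into $\prec$-intervals of size $2^j$, called *$j$-blocks*, for $j\ge0$. We require the following property.

**(R)** For every $J$, finite $F$ and $\varepsilon>0$, there is an equivariant integer function $r$, with finitely many values and constant on $J$-blocks, such that with probability above $1-\varepsilon$ every $v\in F$ preceding the $J$-block of $e$ has $r(v)<r(e)$.

**Lemma 4.** *For a good field $\nu$ and an equivariant set $P$, there is a frame in which $P$ is an initial segment and for which $\nu_z$ is almost surely recoverable.*

*Proof.* Let $g_1,g_2,\dots$ be uniformly dense among the continuous local maps from $([0,1]^d)^\Gamma$ to $\operatorname{Prob}(A)$. Put
$$\Delta_n(z,\prec)=\min_{i\le n}\ \sup_{\prec'}\ \mathbb E_{\nu_z,\prec'}\big[1-g_i(U)(\sigma_e)\big],$$
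where $\prec'$ ranges over the orders agreeing with $\prec$ on $F_n$. By Lemma 2, $\Delta_n$ is measurable and decreases to
$$\Delta(z,\prec)=\inf_i\mathbb E_{\nu_z,\prec}[1-g_i(U)(\sigma_e)].$$
This limit vanishes exactly when $\sigma_e$ is a function of $U$.

We construct schedules with blocks of size $2^j$ and layer functions $\ell_j$. Start with singleton blocks and the two layers $P$ and $\Gamma\setminus P$.

Given schedule $j$, goodness provides $n\ge j$ with $\mathbb E\Delta_n<2^{-j}$ for its random order. Let $\varphi_j$ equal $\Delta_n$ if the blocks meeting $F_n$ have distinct times, and $1$ otherwise. By Lemma 1, there are finite-valued equivariant times for which still $\mathbb E\varphi_j<2^{-j}$. Let $\ell_{j+1}=(\ell_j,\text{time})$, ordered lexicographically.

Within each new layer, divide the first sites of the blocks into two sets of equal density, and match these equivariantly. Concatenate the matched blocks. This gives schedule $j+1$.

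Each schedule defines a partial order, by layer and within blocks, and these partial orders increase with $j$. Ties on $F_n$ at step $j$ have probability below $2^{-j}$, so their union $\prec$ is almost surely total. All blocks are intervals, and $P$ is an initial segment.

We have $\Delta(z,\prec)\le\varphi_j$ for all $j$, so $\Delta=0$ almost surely. Recoverability follows by equivariance. For (R), take $j$ large and rank the $J$-blocks first by $\ell_{j+1}$ and then by their position in their $j$-block. ∎

Fix a frame and a field $\nu$ recoverable for it. Let $\mathcal I$ be the σ-algebra of subsets of $Z$ that are invariant under $z\mapsto v^{-1}z$ whenever $v$ shares a block with $e$. Put $i_v=-\log p_v(\sigma_v)$, and define the *entropy profile*
$$h_\nu=\mathbb E[i_e\mid\mathcal I]\in[0,\log|A|].$$
If $D_J$ is the $J$-block of $e$, then
$$2^{-J}\sum_{v\in D_J}i_v\longrightarrow h_\nu\quad\text{in }L^1.\tag{3}$$
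Indeed, by recoverability $i_e$ is an $L^1$-limit of bounded functions of $(z,U_F)$ with $F$ finite. Given $z$, the block averages of such a function have variance $O(2^{-J})$. Their conditional means converge by the reverse martingale theorem.

### 3.2. Equal profiles give an isomorphism

**Proposition 5.** *Let $\nu,\nu'$ be fields over $Z$, possibly with different alphabets, that are recoverable for the same frame. If $h_\nu=h_{\nu'}$, then $Z\ltimes\nu$ and $Z\ltimes\nu'$ are isomorphic over $Z$.*

*Proof.* Write $\sigma=G_z(U)$ and $\eta=G'_z(U')$ for the two equivariant recovery maps. Approximating $G'$ in $L^1$ by local functions that are Lipschitz in $U'$ gives the following fact.

**(C)** If $U',U''$ are jointly invariant with $z$, and each is iid uniform given $z$, then $\mathbb P(G'(U')_e\ne G'(U'')_e)$ tends to $0$ uniformly as $\mathbb E|U'_e-U''_e|\to0$.

**Step 1: a compact set of joinings.** Let $\xi=(U,R)$, where $R$ is additional iid uniform noise. A *code of level $J$* is an equivariant measurable rule
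$$U'_D=f_D(z,\xi_{\prec D};\xi_D),\qquad D\text{ a }J\text{-block},$$
such that $f_D(z,\xi_{\prec D};\cdot)$ always carries Lebesgue measure to Lebesgue measure. Then $U'$ is iid uniform given $z$. So the law of $(z,G_z(U),G'_z(U'))$ is a joining over $Z$. A code of level $J$ is also a code of every higher level.

Joinings over $Z$ form a compact metrizable space, with convergence tested on products of bounded functions of $z$ and local functions of $(\sigma,\eta)$. Let $\mathcal J$ be the closure of the set of joinings given by codes. It is nonempty, since $U'$ can be read from $R$.

We also consider codes depending on an independent iid parameter $t\in\Omega^\Gamma$. Call a code *finite* if, for some finite $F$ and some $r$ as in (R), the map used on a block with first site $v$ is selected from a finite list of measure-preserving maps, using only $z$, $t_{vF}$, and those $\xi_w$ with
$$w\in vF,\qquad w\prec v,\qquad r(w)<r(v).$$

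Every code is a limit in probability of finite codes. To see this, work on the event that $e$ is the first site of its block $D$. There $f_D$ is a random element of the separable $L^1$-space of measure-preserving maps. Approximate it in probability by a finite-valued element depending on $z$, $t_F$ and $\xi_{F\cap\{w\prec e\}}$. Choose $r$ by (R), use a fixed map on the exceptional event, and extend equivariantly. By (C), the corresponding joinings converge.

**Step 2: $\mathcal J$ is unchanged when $\nu$ and $\nu'$ exchange roles.** Take a finite code without parameter. Start from iid $(U',R')$ and construct $\xi$ by induction on the rank $r$. On a block $D$, the map $f_D$ is already determined. Use $R'_D$ to sample $\xi_D$ from Lebesgue measure conditioned on $f_D(\xi_D)=U'_D$.

Then $\xi_D$ is a function of $z$ and $(U',R')_{\preceq D}$, and it is uniform given $z$ and $(U',R')_{\prec D}$. Its $U$-component is therefore a code in the reverse direction, and it yields the same joining. Taking closures and using symmetry proves the claim.

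**Step 3: nearly deterministic joinings are dense.** Let $\mathcal J_\varepsilon$ consist of the joinings in $\mathcal J$ for which
$$\mathbb P(\eta_e\ne\psi(z,\sigma_K))<\varepsilon$$
for some finite $K$ and Borel $\psi$. This set is relatively open. We show that it is dense.

Fix a code and its joining $\lambda$. Realize $U$ as the innovations of $\sigma$, using noise $V$. Let $J$ be large and let $D$ be a $J$-block. By (2), $\eta_D$ is a function of $z$ and $(\sigma,V,R)_{\preceq D}$. Given $z$ and $(\sigma,V,R)_{\prec D}$, the vector $U'_D$ is uniform. Thus $\sigma_D$ and $\eta_D$ have the conditional laws
$$\alpha=\nu_z(\sigma_D\in\cdot\mid\sigma_{\prec D}),\qquad\beta=\nu'_z(\eta_D\in\cdot\mid\eta_{\prec D}).$$

*(a) Read the noise from random tables.* At the first site of each $J$-block $D$, store an independent table $t_D=(t_D(x))_{x\in A^D}$ of iid copies of $(V,R)_D$. The tables are independent of $\sigma$. Set
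$$(V,R)_D=t_D(\sigma_D).$$
This does not change the law of $(z,\sigma,V,R)$. So $(z,\sigma,\eta)$ still has law $\lambda$, but now $\eta$ is a function of $(z,t,\sigma)$.

*(b) The tables hardly bias $\eta$.* Condition on $z$, on $\sigma_{\prec D}$, and on all tables except $t_D$. Then $\eta_D=y(\sigma_D)$, where $y(x)$ depends only on $x$ and $t_D(x)$. The values $y(x)$ are independent of each other and of $\sigma_D$. If we also condition on $t_D$, the law of $\eta_D$ is
$$\beta^t(y)=\sum_x\alpha(x)1_{\{y(x)=y\}},$$
whose mean is $\beta(y)$.

Given $\sigma_D=x$ and $y(x)=y$, the expectation of $\beta^t(y)$ is at most $\alpha(x)+\beta(y)$. Jensen's inequality gives
$$\mathbb E\,\mathrm{KL}(\beta^t\|\beta)\le\mathbb E\log\Big(1+\frac{\alpha(\sigma_D)}{\beta(\eta_D)}\Big)\le\log2+\mathbb E\Big|\sum_{v\in D}(i_v-i'_v)\Big|,$$
where $i'_v$ is the information function of $\nu'$. For $D=D_J$, the right side is $o(2^J)$, by (3) and the equality of the profiles.

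Let $q_v$ and $q_v^t$ be the conditional laws of $\eta_v$ given the earlier coordinates of $D$, under $\beta$ and $\beta^t$ respectively. The chain rule, mass transport and Pinsker's inequality give
$$\mathbb E\|q^t_e-q_e\|_1\to0\qquad(J\to\infty).\tag{4}$$

*(c) Correct the bias.* Take fresh iid noise $V'$. Let $U^\flat_v$ and $U^\sharp_v$ be the affine images of $V'_v$ in $Q_{\eta_v}(q_v)$ and $Q_{\eta_v}(q_v^t)$ respectively.

The family $U^\flat$ consists of innovations of $\eta$, so $G'(U^\flat)=\eta$. The vector $U^\sharp_D$ is a function of $(z,t,(\sigma,V')_{\preceq D})$, and it is uniform given $(z,t,(\sigma,V')_{\prec D})$.

Write $\sigma=G(\tilde U)$, with innovations $\tilde U$ formed from further fresh noise. By (2), $U^\sharp$ is the output of a code with parameter $t$, applied to $(\tilde U,V')$.

We have $\mathbb P(q_e(\eta_e)<s)=O(s)$, and the endpoints of $Q_a(p)$ are uniformly continuous on $\{p(a)\ge s/2\}$. So (4) implies $\mathbb E|U_e^\flat-U_e^\sharp|\to0$. By (C), the process $\eta^\sharp=G'(U^\sharp)$ satisfies $\mathbb P(\eta_e^\sharp\ne\eta_e)\to0$.

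For large $J$, the law of $(z,\sigma,\eta^\sharp)$ is therefore in any prescribed neighbourhood of $\lambda$. By (a), there are also a finite $K$ and a Borel $\psi$ with
$$\mathbb P(\eta^\sharp_e\ne\psi(z,t_K,\sigma_K))<\varepsilon.\tag{5}$$
By Step 1, we may make the code finite while keeping both properties.

*(d) Freeze the tables.* For every value of $t$, the input and the output of this finite code are each iid given $z$. So $G$ and $G'$ can be approximated by local maps, with errors that do not depend on how $t$ is chosen as a function of $z$.

Use these local maps to compute the probability in (5) and the finitely many integrals defining the neighbourhood. Conditionally on $(z,t)$, these quantities are functions of the kind in Lemma 1. Hence some substitution $t_v=\theta(v^{-1}z)$ keeps both properties. The result is a code without parameter whose joining is close to $\lambda$ and lies in $\mathcal J_\varepsilon$.

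**Step 4: conclusion.** By Baire's theorem, $\eta$ is a function of $(z,\sigma)$ for a generic joining in $\mathcal J$. By Step 2, generically $\sigma$ is also a function of $(z,\eta)$. A joining with both properties is the graph of an isomorphism over $Z$. ∎

### 3.3. Proof of Theorem 3

Take the frame from Lemma 4. Replace the spins outside $P$ by a fixed symbol. Since $P$ is an initial segment, the resulting field is recoverable. Let $\bar h(z)$ be its profile and put $h=\mathbb E\bar h$. Then $h\le\operatorname{density}(P)\log|A|$. For the last assertion of the theorem, use instead a frame in which $L$ is an initial segment; then $h=\mathbb Ei_e$ has the stated lower bound.

Let $b_j\in\{0,1\}$ record which half of $D_j$ contains $e$, and put $u(z)=\sum_{j\ge1}b_j2^{-j}$. This variable is uniform and independent of $\mathcal I$.

For $Y\subset Z$, let $\nu^Y$ be the field with independent uniform symbols on $\{v:v^{-1}z\in Y\}$ and a fixed symbol elsewhere. A field with independent coordinates is recoverable for every order. Take
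$$Y=\{u<\bar h/\log|A|\},\qquad Y'=\{u<h/\log|A|\}.$$

The field $\nu^Y$ has profile $\bar h$, so Proposition 5 identifies it with our field. The sets $Y$ and $Y'$ have equal measure, so moving symbols along an equivariant bijection identifies $\nu^Y$ with $\nu^{Y'}$. Finally, $\nu^{Y'}$ has the constant profile $h$, as does any $B_h$. Apply Proposition 5 again. ∎

## 4. Removing the environment

Let $\mu$ be an invariant measure on $A^\Gamma$. A *pinning* is a restriction $\omega=x|_P$ of a point $x\in\operatorname{supp}\mu$. We view it as an element of $(A\cup\{*\})^\Gamma$, so it records its own domain.

Call $\mu$ **sequentially stable** if there are an equivariant Borel map $\omega\mapsto\mu_\omega\in\operatorname{Prob}(A^\Gamma)$ with $\mu_\emptyset=\mu$, and local maps $\omega\mapsto k_n(\omega)\in\operatorname{Prob}(A^\Gamma)$, such that the following hold for every environment $Z$ and every equivariant pinning $\omega=\omega(z)$.

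* **(P1)** $k_n(\omega)\to\mu_\omega$ almost surely.
* **(P2)** A sample $\sigma\sim\mu_\omega$ almost surely extends $\omega$ and lies in $\operatorname{supp}\mu$. For each equivariant $P\supset\operatorname{dom}\omega$, its conditional law given $(z,\sigma|_P)$ is $\mu_{\sigma|_P}$.
* **(P3)** The field $z\mapsto\mu_{\omega(z)}$ is good.

**Theorem 6.** *If $\mu$ is sequentially stable and the action $X=(A^\Gamma,\mu)$ is faithful, then $X$ is isomorphic to a Bernoulli shift with finite base.*

*Proof.* Apply Theorem 3 with a Bernoulli environment and the empty pinning. It shows that $X$ is a factor of a Bernoulli shift. Hence $X$ is mixing of all orders, and it is free by [TD].

Suppose that the conditional law of $\sigma$ over some environment is $\mu_\omega$. A *round* consists of revealing $\sigma$ on a further equivariant set and adding this information to the environment. By (P2), the conditional law keeps the same form. By (P3) and Theorem 3, each round multiplies the environment by a Bernoulli shift.

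We will find a factor $Z$ of $X$ such that $X\cong Z\times B_a$, and such that $Z\times B_{a'}$ is Bernoulli for some $a'<a$. Fix a small $\delta>0$, to be chosen at the end.

**Step 1: markers that are cheap to find.** For a pattern $w\in A^K$ with $K$ finite, let $[w]$ be its cylinder and put $\zeta(\sigma)=\{g:g^{-1}\sigma\in[w]\}$. For $T\subset\Gamma$, define
$$C(\sigma,T)=T\cup\bigcup\{gK:\ \sigma_{gk}=w_k\text{ for all }k\in K\text{ with }gk\in T\}.$$
This set is found by reading $T$ and then reading every translate of $K$ that has not been ruled out. If $\sigma'$ agrees with $\sigma$ on $C(\sigma,T)$, then
$$C(\sigma',T)=C(\sigma,T),\qquad\zeta(\sigma')=\zeta(\sigma).\tag{6}$$

For each $m\ge1$ we choose a pattern $w_m$, with associated maps $\zeta_m$ and $C_m$, and an iid set $T_m^\circ$. The sets $T_m^\circ$ are independent of $\sigma$ and of each other. We require that

* $\mu[w_m]>0$, and $g[w_m]\cap[w_m]=\emptyset$ for $g\in F_m\setminus\{e\}$;
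* $C_m(\sigma,T_m^\circ)$ has density less than $\delta_m:=2^{-m}\delta$.

Freeness gives a pattern on some finite set $K^0$ with the first property. Choose a symbol of probability $p\in(0,1)$, and append it at $k$ sites that are far from $K^0$ and from each other. Give $T_m^\circ$ density $\delta_m/2$. By multiple mixing, the new pattern has positive probability, and the density of $C_m$ is at most
$$\delta_m/2+(|K^0|+k)\Big[\big(1-(1-p)\delta_m/2\big)^k+o(1)\Big].$$
Choose $k$ large, and then choose the sites far enough apart.

Let $Z_m$ be the factor of $X$ generated by $(\zeta_l)_{l>m}$. It is faithful and mixing, so it is an environment.

**Step 2: replace the independent sets by functions of $\sigma$.** We will choose, successively, sets $T_m$ that are equivariant Borel functions of $(\zeta_l)_{l>m}$, such that $C_m(\sigma,T_m)$ has density less than $\delta_m$. For $0\le N\le\infty$, put
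$$S^N=\bigcup_{m\le N}C_m(\sigma,T_m)\ \cup\bigcup_{m>N}C_m(\sigma,T_m^\circ).$$
We first record two facts that hold for any such choice.

*For finite $N$, the conditional law of $\sigma$ given $(T^\circ,\sigma|_{S^N})$ is $\mu_{\sigma|_{S^N}}$.* Indeed, two rounds starting from $T^\circ$ reveal all $C_m$ with $m>N$. These determine $T_N$. Two more rounds reveal $C_N$, which determines $T_{N-1}$, and so on.

For the second fact, let $f$ be the indicator of a cylinder and let $W$ be finite. Write $\gamma_W(f;\sigma,S)$ for $\mu(f\mid\sigma_{W^c\cup J})$, evaluated at $J=S\cap W$. *For every $N\le\infty$,*
$$\mathbb E\big[f\mid T^\circ,\ \sigma|_{S^N},\ \sigma_{W^c}\big]=\gamma_W(f;\sigma,S^N).\tag{7}$$

To prove this, condition on $T^\circ$ and $\sigma_{W^c}$, which leaves finitely many configurations. It suffices to show that if two of them, $\sigma$ and $\sigma'$, have positive probability and agree on $S^N(\sigma)$, then $S^N(\sigma')=S^N(\sigma)$.

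For finite $N$, this follows from (6) by downward induction on $m$. For $N=\infty$, the Borel–Cantelli lemma lets us assume that $C_m\cap W=\emptyset$ for all large $m$, for both configurations. Every occurrence of $w_m$ lies in $C_m$, so $\zeta_m(\sigma)=\zeta_m(\sigma')$ for all large $m$. Downward induction again applies.

We now make the choices. Define the *defect*
$$\operatorname{def}_{f,n,W}(S)=\mathbb E\,\big|k_n(\sigma|_S)(f)-\gamma_W(f;\sigma,S)\big|.$$
Its integrand is bounded and depends on only finitely many coordinates of $S$.

Suppose $T_1,\dots,T_N$ have been chosen. By the two facts, (P1), and the tail triviality in (P3), there are $n_N\ge N$ and a finite $W_N$ such that
$$\operatorname{def}_{f,n_N,W_N}(S^N)<2^{-N}$$
for the first $N$ cylinder indicators $f$ in a fixed enumeration.

Apply Lemma 1 over $Z_{N+1}$ to the labels $T^\circ_{N+1}$, after integrating out the other variables conditionally on $Z_{N+1}$. It gives a set $T_{N+1}$ that keeps the density bound and changes each of the finitely many defects selected so far by less than $2^{-N-1}$.

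Put $S=S^\infty$. Its density is less than $\delta$, and the density of $S\triangle S^N$ tends to $0$. Hence
$$\operatorname{def}_{f,n_N,W_N}(S)\le2^{1-N}$$
for the first $N$ cylinder indicators.

Let $Z$ be the factor of $X$ generated by $\sigma|_S$. It determines every $\zeta_m$, so it is an environment. By (7), the conditional expectation of $\gamma_W(f;\sigma,S)$ given $Z$ is $\mathbb E[f\mid Z]$. Since $k_n(\sigma|_S)$ is $Z$-measurable, the bound on the defects gives $k_{n_N}(\sigma|_S)(f)\to\mathbb E[f\mid Z]$ in $L^1$. By (P1), the conditional law of $\sigma$ given $Z$ is $\mu_{\sigma|_S}$. Theorem 3 now yields
$$X\cong Z\times B_a.\tag{8}$$

**Step 3: a lower bound for $a$ that is independent of $\delta$.** The measure $\mu$ is tail trivial and $\sigma_e$ is not constant. So there is a finite symmetric set $W\ni e$ with
$$c:=H_\mu(\sigma_e\mid\sigma_{W^c})>0.$$
By (7),
$$H(\sigma_e\mid Z,\sigma_{W^c})\ge c-|W|\delta\log|A|\ge c/2$$
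for small $\delta$.

The Borel graph on $Z$ joining $z$ to $vz$, for $v\in W\setminus\{e\}$, has degree $|W|-1$. It therefore has a proper Borel colouring with $|W|$ colours [KST]. Some colour class carries at least $c/(2|W|)$ of the conditional entropy above. The corresponding equivariant set $L$ satisfies $L\cap W=\{e\}$ whenever $e\in L$. By the last part of Theorem 3, we may take $a\ge c/(2|W|)$ in (8).

**Step 4: absorb $Z$.** Let $E=B_\delta$ be independent of $X$. By Lemma 1, there are $E$-measurable sets $T'_m$ such that $S'=\bigcup_mC_m(\sigma,T'_m)$ has density less than $\delta$. Let $Y$ be the factor of $X\times E$ generated by $E$ and $\sigma|_{S\cup S'}$.

Starting from $E$, we reach $Y$ in four rounds. Reveal $\bigcup_mT'_m$ and then $S'$. This determines every $\zeta_m$, and hence every $T_m$. Then reveal $\bigcup_mT_m$ and finally $S$. So $Y$ is a Bernoulli shift with finite base.

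Starting from $Z\times E$, we reach $Y$ in two rounds, by revealing $\bigcup_mT'_m$ and then $S'$. All revealed sets have density less than $2\delta$. So
$$Y\cong Z\times E\times B_b,\qquad b\le4\delta\log|A|.$$

Choose $\delta$ so small that $\delta+4\delta\log|A|<c/(2|W|)$. In (8) we may use any finite base of entropy $a$. Therefore
$$X\cong Z\times E\times B_b\times B_{a-\delta-b}\cong Y\times B_{a-\delta-b},$$
which is a Bernoulli shift. ∎

## 5. Proof of Theorem A

We verify the hypotheses of Theorem 6.

### 5.1. Monotone Gibbs states

The bounded ratios give $\mu$ full support, so the action is faithful. In this subsection we allow pinnings of individual bits.

Let $\mu^W_\omega$ be the measure proportional to $w$ on configurations that vanish outside $W$ and agree with $\omega$ inside $W$. By the FKG–Holley inequality, it increases stochastically with the pinned values. It also increases with $W$, since enlarging $W$ releases bits that were fixed at $0$. Put
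$$\mu_\omega=\lim_W\mu_\omega^W,\qquad k_n(\omega)=\mu_\omega^{F_n}.$$
This gives (P1).

Let $P\supset\operatorname{dom}\omega$, and let $f$ be increasing and local. For $W'\supset W$,
$$\mu^{W'}_\omega(f\mid\sigma_P)=\mu^{W'}_{\sigma|_P}(f)\ge\mu^W_{\sigma|_P}(f).$$
Integrate against nonnegative local functions of $\sigma_P$, let $W'\uparrow\Gamma$, and then let $W\uparrow\Gamma$. This gives $\mu_\omega(f\mid\sigma_P)\ge\mu_{\sigma|_P}(f)$. On the other hand,
$$\int\mu_{\sigma|_P}(f)\,d\mu_\omega\ge\int\mu^W_{\sigma|_P}(f)\,d\mu_\omega\ge\int\mu^W_{\sigma|_P}(f)\,d\mu^W_\omega=\mu_\omega^W(f)\to\mu_\omega(f).$$
So equality holds almost surely, which proves (P2).

In particular, $\mu_\omega(f\mid\sigma_{W^c})\ge\mu_\omega^W(f)$. The conditional expectation of $f$ on the tail is therefore at least its mean, and hence equal to it. Every $\mu_\omega$ is thus tail trivial. By the previous paragraph it is hereditarily tail trivial.

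Finally, take any order and the innovations $U$ of $\sigma\sim\mu_\omega$. Use $U_W$ to sample $\sigma^W\sim\mu^W_\omega$, bit by bit in the same order. If $\sigma^W\le\sigma$ on the earlier bits of $W$, then the threshold for the next bit of $\sigma^W$ is at most the threshold for $\sigma$. By induction, $\sigma^W\le\sigma$. The marginals converge, so $\sigma^W\to\sigma$ in probability. Hence $\sigma$ is a function of $U$, which proves (P3).

### 5.2. A Lipschitz criterion

**Lemma 7.** *Suppose an equivariant Borel map $\omega\mapsto\mu_\omega$ and constants $C,C_1,C_2,\dots$ have the following properties, for every jointly invariant pair of random pinnings $(\omega,\omega')$.*

1. *Almost surely, $\mu(\cdot\mid\omega|_F)\to\mu_\omega$ along the net of finite sets $F$, and $\mu_\omega$ is hereditarily tail trivial.*
2. *There is an equivariant function $\rho\ge0$ of $(\omega,\omega')$ with $\mathbb E\rho_e\le C\,\mathbb P(\omega_e\ne\omega'_e)$, such that for all finite $D$,*
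$$\|(\mu_\omega-\mu_{\omega'})|_D\|_1\le C_{|D|}\sum_{v\in D}\rho_v.$$

*Then $\mu$ is sequentially stable.*

*Proof.* Take $k_n(\omega)=\mu(\cdot\mid\omega|_{F_n})$. Then (P1) and the support statement in (P2) are immediate. The measure $\mu_\omega(\cdot\mid\sigma_{P\cap F_n})$ is a limit of terms of the net for $\sigma|_P$ whose indices contain $F_n$. Letting $n\to\infty$ proves (P2).

It remains to prove recoverability. Fix a schedule with $k$ layers and block size $N$. Given $z$, the times and $U$, let $\sigma$ and $\sigma'$ be conditionally independent copies of the configuration. It suffices to prove $\sigma=\sigma'$.

For $s\in[0,k]$, let $I_s$ be the set of sites with $\ell-1+\text{time}<s$. Put
$$\omega^s=\omega\cup\sigma|_{I_s},\qquad\omega'^s=\omega\cup\sigma'|_{I_s},\qquad u(s)=\mathbb P(e\in I_s,\ \sigma_e\ne\sigma'_e).$$
Thus $u(s)=\mathbb P(\omega_e^s\ne\omega_e'^s)$.

Let $D$ be the block of $e$, and write $s=i-1+t$ with $0\le t<1$. Condition on $z$ with $\ell(e)=i$, and on the times of all other blocks. The past of $D$ when its time equals $t$ is the same ordered set as $I_s$ when its time exceeds $t$. By (2), the pair $(\sigma,\sigma')$ has the same law on this set in both cases.

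Again by (2), $U_D$ is uniform given the two pasts. Apply (1) to the $dN$ bits of $D$, and use (P2) with the times included in the environment. We obtain
$$\mathbb P\big(\ell(e)=i,\ \sigma_D\ne\sigma'_D\ \big|\ \text{time}(D)=t\big)\le\frac{2dN}{1-t}\,\mathbb E\|(\mu_{\omega^s}-\mu_{\omega'^s})|_D\|_1\le\frac{C'u(s)}{1-t}.$$
The last step uses hypothesis 2 and mass transport. Consequently,
$$u(s)\le C'\int_0^s\frac{u(x)}{1-\{x\}}\,dx,$$
where $\{x\}$ is the fractional part of $x$. Gronwall's inequality gives $u=0$ on $[0,1)$, and continuity gives $u(1)=0$. Repeating this for each layer gives $u(k)=0$. ∎

### 5.3. Summable influence

Set $c(e)=1$. Let $\omega^0\subset\omega$ be finite pinnings. Couple the spins of $D$ one at a time under the two conditional laws. As long as the spins agree, the two conditions differ only by the extra pins of $\omega$, which can be added one at a time. So the total variation distance on $D$ is at most
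$$\sum_{v\in D}\ \sum_{w\in\operatorname{dom}\omega\setminus\operatorname{dom}\omega^0}c(v^{-1}w).$$

Hence the net $\mu(\cdot\mid\omega|_F)$ converges for every pinning; call its limit $\mu_\omega$. Comparing two pinnings through their common part gives hypothesis 2 of Lemma 7, with
$$\rho_v=\sum_wc(v^{-1}w)1_{\{\omega_w\ne\omega'_w\}}.$$

As in the first paragraph of the proof of Lemma 7, $\mu_\omega(\cdot\mid\sigma_P)=\mu_{\omega\cup\sigma|_P}$ for every $P$. The estimate shows that additionally pinning $F_n^c$ has vanishing effect as $n\to\infty$. This is hereditary tail triviality, so Lemma 7 applies.

### 5.4. Determinantal measures

Distinct bits have nonpositive covariance. If some $g\ne e$ acts trivially, every bit is therefore constant, and $\mu$ is the trivial Bernoulli shift. So assume the action is faithful.

Dilate the kernel $K$ to the projection
$$\begin{pmatrix}K&\sqrt{K(1-K)}\\ \sqrt{K(1-K)}&1-K\end{pmatrix}$$
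onto an invariant subspace $H\subset\ell^2(\Gamma\times[2d])$. Then $\mu$ is a marginal of the determinantal measure of $H$.

For disjoint sets of bits $I$ (ones) and $O$ (zeros), write $[I]=\ell^2(I)$ and define
$$M(I,O)=(H\cap[I]^\perp)\vee[O]\ \subset\ M'(I,O)=(H\vee[O])\cap[I]^\perp.$$
Both subspaces decrease with $I$ and increase with $O$. We use two results of Lyons [Ly, §6 and Theorem 7.15].

* For finite $I,O$ of positive probability, the conditioned measure is determinantal with kernel $P_{M(I,O)}+P_{[I]}-P_{[O]}$, where $P_L$ denotes the projection onto $L$.
* Determinantal measures of positive contractions are tail trivial.

For an arbitrary pinning, define $\mu_\omega$ by the same kernel formula, followed by passing to the marginal.

Finite conditionings of determinantal measures are determinantal. So are weak limits, because positive contractions are compact in the weak operator topology. By martingale convergence, $\mu_\omega(\cdot\mid\sigma_P)$ is almost surely determinantal. Hence $\mu_\omega$ is hereditarily tail trivial.

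For subspaces $L$ depending equivariantly on an invariant pair of pinnings, put
$$\dim L=\mathbb E\sum_i\langle P_L\delta_{e,i},\delta_{e,i}\rangle.$$
This is the dimension associated with a faithful finite trace. It therefore satisfies
$$\dim(L\vee L')+\dim(L\cap L')=\dim L+\dim L'.$$
Applying this identity gives
$$\dim M(I,O)=\dim(H\cap[I]^\perp)+\dim[O]-\dim(H\cap[O])=\dim M'(I,O).$$
Thus $M(I,O)=M'(I,O)$ almost surely.

Write $I_F,O_F$ for the parts of $I,O$ over $F$. For finite $F\supset F_n$,
$$M(I,O_{F_n})\subset M(I_F,O_F)\subset M'(I_{F_n},O).$$
The outer terms converge to $M(I,O)$ and $M'(I,O)$. So the middle projections converge along the net, which proves hypothesis 1 of Lemma 7.

For two pinnings, both $M(I,O)$ and $M(I',O')$ lie between
$$M(I\cup I',O\cap O')\quad\text{and}\quad M(I\cap I',O\cup O').$$
Let $R$ be the projection onto the orthogonal difference of these last two subspaces. Its trace is at most
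$$\dim[I\triangle I']+\dim[O\triangle O']\le2d\,\mathbb P(\omega_e\ne\omega'_e).$$

The operator $P_{M(I,O)}-P_{M(I',O')}$ is a contraction supported on the range of $R$. Its $(x,y)$ entry therefore has modulus at most $(R_{xx}+R_{yy})/2$. Cylinder probabilities on $D$ are fixed polynomials in kernel entries of modulus at most $1$. So hypothesis 2 holds with
$$\rho_v=1_{\{\omega_v\ne\omega'_v\}}+\sum_iR_{(v,i),(v,i)}.$$
This completes the proof of Theorem A. ∎

## 6. Proof of Theorem B

Let $\Gamma$ be non-amenable and sofic.

### The code

By Kesten's theorem, there are $s_1,\dots,s_m\in\Gamma$, with repetitions allowed and $4\mid m$, such that
$$\mathsf M=\frac1{2m}\sum_i(s_i+s_i^{-1})$$
has norm at most $1/16$ in the regular representation. To obtain them, take all words of a large fixed length in symmetric generators of a finitely generated non-amenable subgroup, each repeated four times.

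Fix a prime $q>2m$, and in this section let $A=\mathbb F_q^m$. Take an $(m/4)\times2m$ Vandermonde matrix $\mathsf H$ with distinct nodes. Every nonzero vector in its kernel has more than $m/4$ nonzero entries. Define
$$w_v(x)=(x_v^i,\ x^i_{vs_i^{-1}})_{i\le m},\qquad X=\{x\in A^\Gamma:\mathsf Hw_v(x)=0\text{ for all }v\}.$$
The entry $x_v^i$ occurs in both $w_v$ and $w_{vs_i}$. So for $x\in X$,
$$w_v(x)\ne0\ \Longrightarrow\ w_{v'}(x)\ne0\text{ for at least $1/8$ of the $2m$ neighbours }v'=vs_i^{\pm1}.\tag{9}$$

### A minimal subcode

Let $\pi:\Gamma\to\operatorname{Sym}(V)$ be a map. For $x\in A^V$, the pullback name at $v$ is $\Pi_vx=(x(\pi(g)^{-1}v))_{g\in\Gamma}$. For a local linear form $\ell$ on $A^\Gamma$, put $\ell_v(x)=\ell(\Pi_vx)$. For a finite set $R$ of such forms, let
$$C(R,\pi)=\{x\in A^V:\ell_v(x)=0\text{ for all }\ell\in R,\ v\in V\}.$$

Along a sofic approximation, $(\ell\circ g)_v=\ell_{\pi(g)v}$ for all but $o(|V|)$ vertices. So adding finitely many translates and linear combinations of members of $R$ changes $\dim C(R,\pi)$ by $o(|V|)$.

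For a closed invariant subspace $Y\subset X$, let $Y^\perp$ be the space of local forms vanishing on $Y$. Call $Y$ *large* if
$$\liminf_n\frac{\dim C(R,\pi_n)}{|V_n|}\ge\frac{3m}4$$
for every finite $R\subset Y^\perp$ and every sofic approximation $(\pi_n)$.

Counting equations shows that $X$ is large. The intersection of a chain of large subspaces is large, since its annihilator is the union of their annihilators. By Zorn's lemma, there is a minimal large subspace $Y$. Our action is $Y$ with its Haar measure.

If $\ell\notin Y^\perp$, then imposing all translates of $\ell$ on $Y$ gives a subspace that is not large. Comparing dimensions and passing to a subsequence yields the following statement.

**(∗)** For each $\ell\notin Y^\perp$, there are $\varepsilon_\ell>0$ and a sofic approximation $\Sigma_\ell=(\pi_n)$ such that, for every finite $R\subset Y^\perp$ and all large $n$, the forms $(\ell_v)_{v\in V_n}$ have rank at least $\varepsilon_\ell|V_n|$ on $C(R,\pi_n)$.

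### Mixing and freeness

Suppose distinct elements $g_1,\dots,g_k$ fix the nonzero class $\ell+Y^\perp$. Put the forms $\ell\circ g_i-\ell$ in $R$. On $C(R,\pi_n)$, all but $o(|V_n|)$ of the forms $\ell_v$ then coincide in groups of size at least $k$. By (∗), $k\le1/\varepsilon_\ell$.

So every nontrivial character of $Y$ has finite stabilizer. Consequently $L_0^2(Y)$ embeds in a multiple of the regular representation, and $Y$ is mixing.

If some $g\ne e$ acted trivially, the equations $x_e=x_g$ would force dimension at most $(m/2+o(1))|V_n|$. This contradicts largeness. So the action is faithful, and it is free by [TD].

### Positive entropy

Enumerate the forms outside $Y^\perp$ as $\ell^1,\ell^2,\dots$, and choose finite sets $R_k\uparrow Y^\perp$.

A diagonal product of sofic approximations is a sofic approximation. An element of $C(R,\pi)$ pulls back to an element of $C(R,\pi\times\pi')$ with the same pullback names.

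Fix $k$, and take the product of $N$ copies of each of $\Sigma_{\ell^1},\dots,\Sigma_{\ell^k}$. By (∗), for $i\le k$ the proportion of vertices $v$ at which $\ell^i_v$ vanishes identically on $C(R_k,\cdot)$ is eventually at most $(1-\varepsilon_{\ell^i})^N$. Choose $N$ so that all these numbers are below $1/k$.

Now choose a late term of this product that is $(F_k,1/k)$-sofic and has
$$\dim C(R_k,\cdot)\ge(3m/4-1/k)|V|.$$
This is possible because $Y$ is large. Let $\pi_k$ be the disjoint union of $k$ copies of this term, and put $\Sigma=(\pi_k)$.

Let $x$ be uniform in $C(R_k,\pi_k)$. The Fourier coefficient of its empirical measure at a form $\ell$ is
$$|V_k|^{-1}\sum_ve^{2\pi\mathrm i\,\ell_v(x)/q}.$$
It equals $1$ for $\ell\in R_k$. For $\ell=\ell^i$ with $i\le k$, its mean is at most $1/k$. Its variance is also at most $1/k$, because the $k$ copies are independent.

Thus the empirical measures converge in probability to Haar measure on $Y$. For each neighbourhood of that measure, most elements of $C(R_k,\pi_k)$ are eventually microstates. Hence
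$$h_\Sigma(Y)\ge\tfrac34m\log q>0.$$

### No Bernoulli direct factor

Suppose $\Phi:Y'\times K^\Gamma\to Y$ is an isomorphism, where $K^\Gamma$ is a Bernoulli shift. Sample $(y,b)$, and obtain $b^t$ by resampling each coordinate of $b$ independently with probability $t$. Put
$$x^t=\Phi(y,b)-\Phi(y,b^t)\in X,\qquad f=1_{\{w_e(x^t)\ne0\}},\qquad\alpha(t)=\mathbb Ef.$$

The function $f$ is defined on the product of $Y'$ with a Bernoulli shift. Since $Y'$ is a factor of $Y$, the mean-zero Koopman representation of this product embeds in a multiple of the regular representation. By (9),
$$\frac{\alpha(t)}8\le\langle\mathsf Mf,f\rangle\le\alpha(t)^2+\frac{\alpha(t)}{16}.$$
So either $\alpha(t)=0$ or $\alpha(t)\ge1/16$.

Approximating the coordinates of $\Phi$ by functions that are local in $b$ shows that $\alpha(t)\to0$ as $t\to0$. Hence $\alpha(t)=0$ for some $t>0$. By invariance, $x^t=0$ almost surely. Since $\Phi$ is injective on a conull set, $b=b^t$ almost surely. The base $K$ is therefore trivial. ∎
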